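\documentclass{article}
\usepackage{microtype}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\rk}{\operatorname{rk}}

\title{A proof of the Charney--Davis conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Flag complexes are the combinatorial model of non-positive curvature. In 1995,
Charney and Davis conjectured that the mean reduced Euler characteristic of the
induced subcomplexes of an odd-dimensional flag sphere has a sign which depends
only on the dimension. Davis and Okun proved this for $3$-spheres.

In this article, we prove the conjecture in all dimensions. It follows that
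every closed, non-positively curved cubical manifold of dimension $2k$ satisfies
$(-1)^k\chi\geq 0$. We also extend the inequality to all odd-dimensional flag
manifolds, with a correction term in their Betti numbers. The proof studies an analogue of the
average Betti numbers of induced subcomplexes in the
theory of tight triangulations, with coefficients in a skew field of
characteristic two.
\end{abstract}

\bigskip
\noindent
{\bf 1998 ACM Subject Classification}: G.2.1 Combinatorics

\section{Introduction}

{\em Curvature} is a local quantity with global consequences. For instance, a
closed surface of non-positive curvature has non-positive Euler characteristic.
A conjecture going back to Hopf predicts the same in all even dimensions: a
closed, non-positively curved manifold $M$ of dimension $2k$ should satisfy
$(-1)^k\chi(M)\geq 0$.

For manifolds built from Euclidean cubes, both sides of this statement are
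combinatorial. By a criterion of Gromov \cite{Gromov}, the curvature is
non-positive exactly when all vertex links are {\em flag} complexes. Moreover, a
vertex with link $L$ contributes
$$ \kappa(L) = \sum_{\sigma\in L}\left(-\tfrac12\right)^{|\sigma|}
 = 1-\frac{f_0}{2}+\frac{f_1}{4}-\frac{f_2}{8}+\cdots $$
to the Euler characteristic, where $f_i$ counts the $i$-dimensional faces of
$L$. This led Charney and Davis \cite{CD} to conjecture that
$(-1)^k\kappa(L)\geq 0$ for every flag homology sphere $L$ of dimension $2k-1$.

\medskip
For $k=1$, the conjecture says that a flag circle has at least four vertices.
Davis and Okun \cite{DO} settled the case $k=2$ by proving the Singer conjecture
on $\ell^2$-homology for the corresponding Coxeter groups. (A proof of the Singer
conjecture for all aspherical $4$-manifolds has recently been announced
\cite{OpenAI}.) In higher dimensions, the inequality is known for barycentric
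subdivisions, by work of Stanley \cite{Stanley} and Karu \cite{Karu}, and for
locally convex polytopal fans, by work of Leung and Reiner \cite{LR}. To the best
of our knowledge, the general statement has remained open for every $k\geq 3$.

\medskip
In Section~\ref{sec:proofs} of this article, we prove it for all $k$.

\begin{theorem}
	\label{thm:cd}
	Let $L$ be a flag $\F$-homology sphere of dimension $2k-1$, $k\geq 1$. Then
	$(-1)^k\kappa(L)\geq 0$.
\end{theorem}

The hypothesis covers all flag triangulations of spheres, and more generally the
flag integral homology spheres considered in \cite{CD}.

\begin{corollary}
	\label{cor:hopf}
	Let $M$ be a closed $2k$-manifold with the structure of a non-positively
	curved cube complex. Then $(-1)^k\chi(M)\geq 0$.
\end{corollary}

The same method applies to flag triangulations of arbitrary closed manifolds.

\begin{theorem}
	\label{thm:mfld}
	Let $L$ be a closed flag $\F$-homology manifold of dimension $2k-1$,
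	$k\geq 1$. Then
	$$ (-1)^k\kappa(L) \;\geq\; \sum_{i=0}^{k-1}(-1)^{k-1-i}\,\tilde\beta_i(L,\F). $$
	In particular, every connected closed flag $3$-manifold satisfies
	$$f_1-5f_0+16\;\geq\; 16\,\beta_1(L,\F).$$
\end{theorem}

The last inequality was conjectured, for Betti numbers over any field, by Bibby,
Odesky, Wang, Wang, Zhang and Zheng \cite{Bibby}, who showed that it would be
sharp for every value of $\beta_1$. Theorem~\ref{thm:mfld} confirms their
conjecture in characteristic two, and hence in characteristic zero.

\medskip
Our setting resembles the approach to tightness of Bagchi, Burton, Datta, Singh
and Spreer \cite{Tight}, which builds on \cite{BD}. They collect the Betti
numbers of all induced subcomplexes in one weighted sum, the {\em
$\sigma$-vector}, and obtain global information from the induced subcomplexes of
the vertex links. The number $\kappa(L)$ is the alternating sum of such a vector,
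with uniform weights. We replace its entries by a version with twisted
coefficients, which has the same alternating sum, and show that for a flag sphere
only the middle entry survives.

There are two steps. In Section~\ref{sec:links}, we add one vertex at a time and
show that, for the {\em tensor square} of the coefficient system, no induced
subcomplex has homology in positive degree. In Section~\ref{sec:square}, we show
that in characteristic two the vanishing of cohomology for a tensor square up to
degree $2m$ forces its vanishing for the original system up to degree $m$.
Poincar\'e duality connects the two statements.

\medskip
Several ingredients come from earlier work. The plan of concentrating a twisted
homology theory in the middle degree, and the induction over vertex links, are
due to Davis and Okun \cite{DO}. Skew fields have been used in place of
$\ell^2$-coefficients by Avramidi, Okun and Schreve \cite{AOS2}, among others.
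Those we need are provided by Cohn \cite{Cohn} and Jaikin-Zapirain \cite{JZ}; see
also \cite{FS} for related constructions along graphs of groups. The use of
squares in characteristic two is inspired by the work of Papadakis and Petrotou
on the $g$-conjecture \cite{PP}.

\section{Preliminaries}

\subsection{Flag complexes and homology manifolds}

Throughout, $L$ is a finite simplicial complex with vertex set $V$, and $n=|V|$.
The empty set is a face, and $|\sigma|$ is the number of vertices of a face
$\sigma$. We write $L[W]$ for the subcomplex induced by $W\subseteq V$, and
$W_v$ for the set of neighbours of a vertex $v$ which lie in $W$.

The complex $L$ is {\em flag} if every set of pairwise adjacent vertices is a
face. We use this property only in the form
\begin{equation}
	\label{eq:flag}
	\lk_{L[W]}(v) = L[W_v] \qquad \text{for all } v\in W\subseteq V.
\end{equation}

We call $L$ a {\em (closed) $\F$-homology $(d-1)$-manifold} if the link of every
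non-empty face $\sigma$ has the reduced $\F$-homology of a sphere of dimension
$d-1-|\sigma|$. Here $\{\emptyset\}$ is the sphere of dimension $-1$. If this
also holds for $\sigma=\emptyset$, then $L$ is an {\em $\F$-homology sphere}.

\subsection{Combinatorial invariants and cube complexes}
\label{ssec:cubes}

The $\sigma$-vector of \cite{Tight,BD} has entries
$\sum_{W}\tilde\beta_i(L[W])/\binom{n}{|W|}$. A face $\sigma$ lies in a fraction
$2^{-|\sigma|}$ of all induced subcomplexes. So if we give every $W$ the weight
$2^{-n}$ instead, we obtain
$$ \kappa(L) = \sum_{j\geq 0}(-1)^j\, 2^{-n}\sum_{W\subseteq V}\tilde\beta_{j-1}(L[W]). $$
The inner sum is known to be the $j$-th Betti number of a single space $X$
\cite{BBCG}. We define $X$ together with some auxiliary spaces.

Let $\mathbb{T}\subset\mathbb{C}$ be the unit circle, divided by the points
$\pm1$ into two closed arcs $I_+$ and $I_-$. For $U\subseteq W\subseteq V$, define
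the subspaces of $\mathbb{T}^V$
\begin{align*}
	S(W) &= \bigcup_{\sigma\in L[W]} \mathbb{T}^{\sigma}\times\{1\}^{V\setminus\sigma},\\
	X(W,U) &= \bigcup_{\sigma\in L[W]} \mathbb{T}^{\sigma\cap U}\times
		I_+^{\,\sigma\setminus U}\times\{\pm1\}^{V\setminus\sigma},
\end{align*}
and set $X=X(V,\emptyset)$. The space $X$ is a cube complex with $2^{n-|\sigma|}$
cubes of dimension $|\sigma|$ for each face $\sigma$. Hence
\begin{equation}
	\label{eq:chi}
	\chi(X)=2^n\kappa(L).
\end{equation}

The space $S(W)$ is the Salvetti complex of $L[W]$, with one cell for each face.
The fundamental group of $S(V)$ is the right-angled Artin group
$$ G=\langle\, a_v,\ v\in V \mid a_ua_v=a_va_u \text{ for all edges } uv \text{ of } L\,\rangle. $$
Let $G_W$ be the subgroup generated by the $a_v$ with $v\in W$. Deleting all other
generators defines a retraction $G\to G_W$, and $G_W$ is the right-angled Artin
group of $L[W]$.

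Squaring every coordinate maps $X(W,U)$ into $S(W)$. For $U=W$ this map is a
regular covering with group $(\mathbb{Z}/2)^V$ (compare \cite{DJ}). Every left
$\F G$-module thus defines a local coefficient system on all of these spaces,
which we denote by the same letter.

\subsection{Duality}

Let $X^0$ be the set of the $2^n$ vertices of $X$. Let $Y$ be the subcomplex of
the barycentric subdivision of $X$ induced by the barycentres of the cubes of
positive dimension. We need the following form of Poincar\'e--Lefschetz duality.

\begin{lemma}
	\label{lem:dual}
	Let $L$ be an $\F$-homology $(d-1)$-manifold, and let $\mathcal{M}$ be a local
	system of $\F$-vector spaces on $X$.
	\begin{enumerate}[(i)]
	\item $H^i(Y,\mathcal{M})\cong H_{d-i}(X,X^0;\mathcal{M})$ for all $i$.
	\item If $L$ is an $\F$-homology sphere, then
		$H^i(X,\mathcal{M})\cong H_{d-i}(X,\mathcal{M})$ for all $i$.
	\item $H_j(X,Y;\mathcal{M})\cong\bigoplus_{x\in X^0}\tilde H_{j-1}(L,\F)\otimes \mathcal{M}_x$
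		for all $j$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	Let $Q$ be a cube of $X$ belonging to the face $\sigma$. Its dual block is a
	cone whose base is the barycentric subdivision of $\lk_L(\sigma)$, and
	$\mathcal{M}$ is constant on this cone. The space $X$ arises from $Y$ by adding
	the dual blocks of the vertices along their bases, which gives (iii).

	If $\sigma\neq\emptyset$, the cohomology of the block relative to its base is
	the fibre $\mathcal{M}_Q$, in degree $d-\dim Q$ only. Filtering $Y$ by the
	dimension of the blocks, we see that $H^*(Y,\mathcal{M})$ is computed by a
	complex with one summand $\mathcal{M}_Q$ in degree $d-\dim Q$ for each cube $Q$
	of positive dimension. The mod $2$ fundamental class of each base is the sum of
	all its top-dimensional simplices. So the coboundary sends $\mathcal{M}_Q$ to
	the facets of $Q$ by parallel transport. This is the cellular chain complex of
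	$(X,X^0)$, which proves (i). For (ii), include the blocks of the vertices.
\end{proof}

\subsection{Universal skew fields}

Let $R$ be a ring. An {\em $R$-field} is a skew field $K$ with a homomorphism
$R\to K$. For a matrix $A$ over $R$, we write $\rk_K(A)$ for the rank of its
image. The $R$-field $K$ is {\em epic} if the image of $R$ generates it as a skew
field. An epic $R$-field $K$ is {\em universal} if $\rk_K(A)\geq\rk_{K'}(A)$ for
all matrices $A$ and all $R$-fields $K'$.

\begin{theorem}[Cohn {\cite[Chapters 4 and 5]{Cohn}}]
	\label{thm:cohn}
	\leavevmode
	\begin{enumerate}[(i)]
	\item Two epic $R$-fields with the same rank function are isomorphic as
		$R$-fields.
	\item Let $K_0\subseteq K_1$ be skew fields, and let
		$R=K_1*_{K_0}K_0[a,a^{-1}]$ be the ring obtained from $K_1$ by freely
		adjoining a unit $a$ which commutes with $K_0$. Then there is a universal
		$R$-field $K$. Moreover, every ring homomorphism from $R$ which inverts all
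		matrices that become invertible over $K$ factors uniquely through $K$.
	\end{enumerate}
\end{theorem}

Part (ii) combines two standard facts. A coproduct of free ideal rings over a skew
field is a free ideal ring, and the universal localisation of a free ideal ring at
its full matrices is its universal field of fractions.

\begin{theorem}[Jaikin-Zapirain \cite{JZ}]
	\label{thm:jz}
	Let $H$ be a group which is residually (locally indicable and amenable), and
	let $\mathbb{F}$ be a field. Then $\mathbb{F}H$ embeds in a universal
	$\mathbb{F}H$-field.
\end{theorem}

Right-angled Artin groups are residually torsion-free nilpotent \cite{DK}, so
Theorem~\ref{thm:jz} applies to $G$.

\section{A twisted $\sigma$-vector}

From now on, $D$ is the universal $\F G$-field, and $D_W\subseteq D$ is the skew
subfield generated by $G_W$.

\begin{lemma}
	\label{lem:field}
	\leavevmode
	\begin{enumerate}[(i)]
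	\item For every $W\subseteq V$, the $\F G_W$-field $D_W$ is universal.
	\item There is an anti-automorphism $x\mapsto x^*$ of $D$ with $g^*=g^{-1}$
		for all $g\in G$.
	\item For every $W\subseteq V$, we have $D\otimes_{\F G_W}D=D\otimes_{D_W}D$.
	\end{enumerate}
\end{lemma}

\begin{proof}
	(i) Any $\F G_W$-field $K$ becomes an $\F G$-field through the retraction
	$G\to G_W$. Hence $\rk_K(A)\leq\rk_D(A)=\rk_{D_W}(A)$ for every matrix $A$ over
	$\F G_W$.

	(ii) The map $g\mapsto g^{-1}$ makes the opposite ring $D^{\rm op}$ an epic
	$\F G$-field. Its rank function is $A\mapsto\rk_D(A^\dagger)$, where $A^\dagger$
	arises from $A$ by transposing and inverting all group elements. By
	universality, $\rk_D(A^\dagger)\leq\rk_D(A)$. Since $A^{\dagger\dagger}=A$,
	equality holds, and Theorem~\ref{thm:cohn}(i) applies.

	(iii) Consider the elements $c\in D$ such that $xc\otimes y=x\otimes cy$ in
	$D\otimes_{\F G_W}D$ for all $x,y$. They form a subring which contains $G_W$ and
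	is closed under inversion of non-zero elements. So it contains $D_W$.
\end{proof}

Let $E$ be $D$ with $G$ acting by left multiplication. This action commutes with
right multiplication by $D$, so homology groups with coefficients in $E$ are right
$D$-vector spaces.

\begin{definition}[Twisted $\sigma$-vector]
	For $j\geq 0$, we set
	$$ s_j(L)=2^{-n}\dim_D H_j(X,E). $$
\end{definition}

The cellular chain complex of $X$ has one copy of $D$ for each cube. By
\eqref{eq:chi} we therefore have
\begin{equation}
	\label{eq:euler}
	\kappa(L)=\sum_{j\geq 0}(-1)^j s_j(L).
\end{equation}

The dual module $E^\vee=\operatorname{Hom}_D(E,D)$ is $D$ with the action
$g\cdot x=xg^{-1}$. The map $x\mapsto x^*$ is an isomorphism $E\to E^\vee$ of
$\F G$-modules. Moreover, the cochain complex with coefficients in $E^\vee$ is the
$D$-linear dual of the chain complex with coefficients in $E$. Thus, for $Z=X$ and
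for $Z=Y$,
\begin{equation}
	\label{eq:uct}
	H^j(Z,E)=0 \quad\Longleftrightarrow\quad H_j(Z,E)=0 .
\end{equation}

Finally, let $N=E\otimes_{\F}E$, with the diagonal action of $G$. Applying
$x\mapsto x^*$ to the first factor identifies $N$ with $D\otimes_{\F}D$, where
$g(x\otimes y)=xg^{-1}\otimes gy$. Now $H_0(S(W),N)$ is the space of
$G_W$-coinvariants of $N$. By Lemma~\ref{lem:field}(iii), this gives
\begin{equation}
	\label{eq:h0}
	H_0(S(W),N)\cong D\otimes_{D_W}D .
\end{equation}

\section{Vertex links and the homology of the tensor square}
\label{sec:links}

In this section, $L$ is an arbitrary flag complex. Our aim is the following.

\begin{theorem}
	\label{thm:acyclic}
	If $L$ is flag, then $H_i(X,N)=0$ for all $i>0$.
\end{theorem}

As in the theory of tightness, the main point is the injectivity of a map between
the homology groups of two induced subcomplexes. Here these are the link and the
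deletion of a vertex. We prove it by extending a derivation to a universal
localisation, a technique found in work of Bergman and Dicks \cite{BergmanDicks}.

\begin{lemma}
	\label{lem:inj}
	Let $v\in W\subseteq V$, and write $K_0=D_{W_v}$, $K_1=D_{W\setminus\{v\}}$ and
	$a=a_v$. Then the map
	$$ \mu\colon D\otimes_{K_0}D\to D\otimes_{K_1}D,\qquad
	x\otimes y\mapsto xa\otimes y+x\otimes ay, $$
	is well defined and injective.
\end{lemma}

\begin{proof}
	The centraliser of $a$ in $D$ is a skew field containing $G_{W_v}$. So $a$
	commutes with $K_0$, and $\mu$ is well defined. Set $K=D_W$ and
	$R=K_1*_{K_0}K_0[a,a^{-1}]$. The presentation of $G_W$ and the definition of $R$
	give homomorphisms
	$$ \F G_W\to R\to K $$
	whose composition is the inclusion.

	\medskip
	We first show that $K$ is the universal $R$-field. Let $K'$ be the universal
	$R$-field of Theorem~\ref{thm:cohn}(ii). The skew subfield of $K'$ generated by
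	$G_W$ contains $a$ and the image of $K_1$, so it is all of $K'$. Hence $K'$ is
	an epic $\F G_W$-field. For matrices over $\F G_W$ we have $\rk_{K'}\geq\rk_K$ by
	the universality of $K'$, and $\rk_K\geq\rk_{K'}$ by Lemma~\ref{lem:field}(i).
	Thus there is an isomorphism $K'\to K$ of $\F G_W$-fields. The resulting map
	$R\to K'\to K$ agrees with the given map $R\to K$ on $a$ and on
	$G_{W\setminus\{v\}}$. It therefore agrees with it on $K_1$, and so on $R$.

	\medskip
	Next, let $B=K\otimes_{K_0}K$, and consider the ring $K\oplus B$ with product
	$$(x,b)(x',b')=(xx',\,xb'+bx').$$
	The element $(a,1\otimes 1)$ is a unit which commutes with $(c,0)$ for all
	$c\in K_0$. So there is a homomorphism $R\to K\oplus B$ with
	$$ c\mapsto(c,0)\ \text{ for } c\in K_1, \qquad a\mapsto(a,1\otimes 1). $$
	The ideal $B$ has square zero. Hence every matrix over $R$ which becomes
	invertible over $K$ also becomes invertible over $K\oplus B$. By
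	Theorem~\ref{thm:cohn}(ii), our homomorphism extends to $K$, and by uniqueness
	the first component of the extension is the identity. Its second component is an
	additive map $\theta\colon K\to B$ with
	$$ \theta(xy)=\theta(x)y+x\theta(y),\qquad \theta(K_1)=0,\qquad \theta(a)=1\otimes 1 . $$

	Define $\varphi\colon K\otimes_{K_1}K\to B$ by $\varphi(x\otimes y)=x\theta(y)$.
	This is well defined, because $\theta(cy)=c\theta(y)$ for $c\in K_1$. Let
	$\mu_K\colon B\to K\otimes_{K_1}K$ be given by the same formula as $\mu$. Then
	$$ \varphi\mu_K(x\otimes y)=xa\theta(y)+x\theta(ay)=x\theta(a)y=x\otimes y, $$
	so $\mu_K$ is injective. Finally, $\mu$ arises from the $K$-bimodule map $\mu_K$
	by tensoring with $D$ over $K$ on both sides. As $K$ is a skew field, this
	preserves injectivity.
\end{proof}

\begin{lemma}
	\label{lem:salvetti}
	We have $H_i(S(W),N)=0$ for all $W\subseteq V$ and all $i>0$.
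\end{lemma}

\begin{proof}
	We use induction on $|W|$. The space $S(\emptyset)$ is a point. Otherwise, pick
	$v\in W$ and set $W'=W\setminus\{v\}$. By \eqref{eq:flag}, the cells of $S(W)$
	outside $S(W')$ are the products of the $1$-cell of $v$ with the cells of
	$S(W_v)$. The exact sequence of the pair thus reads
	$$ H_i(S(W'),N)\to H_i(S(W),N)\to H_{i-1}(S(W_v),N)\to H_{i-1}(S(W'),N). $$
	For $i>0$ the first term vanishes by induction, and for $i>1$ so does the third.

	For $i=1$, the last map is induced by $1+a_v$. Under \eqref{eq:h0} it becomes
	$$ x\otimes y\;\mapsto\; x\otimes y+xa_v^{-1}\otimes a_vy=\mu(xa_v^{-1}\otimes y). $$
	The map $x\otimes y\mapsto xa_v^{-1}\otimes y$ is an automorphism of
	$D\otimes_{D_{W_v}}D$. Hence the last map is injective by Lemma~\ref{lem:inj},
	and $H_1(S(W),N)=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:acyclic}]
	We show that $H_i(X(W,U),N)=0$ for all $i>0$ and all $U\subseteq W\subseteq V$.
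	We use induction on $|W|$ and, for fixed $W$, on $|W\setminus U|$.

	\medskip
	{\bf Case 1}: $U=W$. Let $P$ be the group ring of $(\mathbb{Z}/2)^V$ over $\F$,
	on which $a_v$ acts by multiplication with the $v$-th generator. The covering
	$X(W,W)\to S(W)$ gives
	$$ H_i(X(W,W),N)\cong H_i(S(W),N\otimes_{\F}P). $$
	The augmentation ideal of $P$ is nilpotent, and $G$ acts trivially on the
	quotients of its successive powers. So $N\otimes_{\F}P$ has a finite filtration
	with all quotients isomorphic to $N$. The claim follows from
	Lemma~\ref{lem:salvetti}.

	\medskip
	{\bf Case 2}: There is a vertex $v\in W\setminus U$. Set $U'=U\cup\{v\}$. The
	space $X(W_v,U\cap W_v)$ is the disjoint union of two parts, on which the $v$-th
	coordinate is $1$ and $-1$ respectively. Let $Z$ be the first part. By
	\eqref{eq:flag}, the space $X(W,U')$ arises from $X(W,U)$ by attaching
	$I_-\times Z$ along $\partial I_-\times Z$. This gives an exact sequence
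	$$ H_i(Z,N)\to H_i(X(W,U),N)\to H_i(X(W,U'),N). $$
	For $i>0$, the first term vanishes because $|W_v|<|W|$, and the last term
	vanishes because $|W\setminus U'|<|W\setminus U|$.
\end{proof}

\section{A squaring argument in characteristic two}
\label{sec:square}

We now pass from a tensor square back to its factor. The following statement holds
for arbitrary complexes and coefficient systems.

\begin{theorem}
	\label{thm:square}
	Let $Z$ be a finite simplicial complex, let $\mathcal{E}$ be a local system of
	$\F$-vector spaces on $Z$, of any dimension, and let $m\geq 0$. If
	$H^i(Z,\mathcal{E}\otimes_{\F}\mathcal{E})=0$ for all $i\leq 2m$, then
	$H^j(Z,\mathcal{E})=0$ for all $j\leq m$.
\end{theorem}

The proof uses Steenrod's cup-$i$ coproducts \cite{Steenrod}. These are linear maps
$\Delta_i\colon C_*(Z,\F)\to C_*(Z,\F)\otimes C_*(Z,\F)$ of degree $i\geq 0$ with
the following properties:
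\begin{itemize}
	\item for a simplex $\rho$, the chain $\Delta_i(\rho)$ is a sum of tensor
		products of faces of $\rho$;
	\item $\Delta_i(\rho)=\rho\otimes\rho$ if $\dim\rho=i$;
	\item $\partial\Delta_i+\Delta_i\partial=(1+T)\Delta_{i-1}$, where $T$
		exchanges the two factors and $\Delta_{-1}=0$.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:square}]
	Let $\mathcal{N}=\mathcal{E}\otimes_{\F}\mathcal{E}$, and let $\tau$ exchange
	its factors. Since $(1+\tau)^2=0$, the subsystem $\Lambda=\operatorname{im}(1+\tau)$
	is contained in $\Gamma=\ker(1+\tau)$. The map $e\mapsto e\otimes e$ is additive
	modulo $\Lambda$ and commutes with parallel transport. Choosing a basis of a
	fibre shows that it is an isomorphism $\mathcal{E}\to\Gamma/\Lambda$. So we have
	exact sequences of local systems
	$$ 0\to\Gamma\to\mathcal{N}\to\Lambda\to 0
	\qquad\text{and}\qquad
	0\to\Lambda\to\Gamma\to\mathcal{E}\to 0 . $$

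	We show by induction on $j\leq m$ that $H^j(Z,\Gamma)$, $H^j(Z,\Lambda)$ and
	$H^j(Z,\mathcal{E})$ all vanish. This is trivial for $j=-1$. For
	$0\leq j\leq m$, the exact sequences
	\begin{align*}
		&H^{j-1}(Z,\Lambda)\to H^j(Z,\Gamma)\to H^j(Z,\mathcal{N}),\\
		&H^{j-1}(Z,\mathcal{E})\to H^j(Z,\Lambda)\to H^j(Z,\Gamma)
	\end{align*}
	give first $H^j(Z,\Gamma)=0$ and then $H^j(Z,\Lambda)=0$. It remains to show that
	every cocycle $\alpha\in C^j(Z,\mathcal{E})$ lifts to a cocycle with values in
	$\Gamma$, since it is then a coboundary.

	\medskip
	For $0\leq i\leq j$, define
	$$ p_i=(\alpha\otimes\alpha)\circ\Delta_i\in C^{2j-i}(Z,\mathcal{N}). $$
	Here $\alpha\otimes\alpha$ is zero outside bidegree $(j,j)$, and the values of
	$\alpha$ on the faces of a simplex are transported to that simplex. Set
	$p_{-1}=0$. We have $(\alpha\otimes\alpha)\partial=0$ and
	$(\alpha\otimes\alpha)T=\tau(\alpha\otimes\alpha)$. Therefore
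	$$ \delta p_i=(1+\tau)p_{i-1},\qquad\text{and}\qquad
	p_j(\rho)=\alpha(\rho)\otimes\alpha(\rho) $$
	for every $j$-simplex $\rho$.

	Starting with $b_{-2}=b_{-1}=0$, we choose cochains
	$b_i\in C^{2j-i-1}(Z,\mathcal{N})$, $0\leq i<j$, such that
	$$ \delta b_i=c_i,\qquad\text{where } c_i=p_i+(1+\tau)b_{i-1}. $$
	This is possible. Indeed, once $b_{i-1}$ is chosen, we have
	$$ \delta c_i=(1+\tau)(p_{i-1}+\delta b_{i-1})=(1+\tau)^2b_{i-2}=0, $$
	and $c_i$ has degree $2j-i\leq 2m$, so it is a coboundary by hypothesis.

	The same computation shows that $c_j=p_j+(1+\tau)b_{j-1}$ is a cocycle. It takes
	values in $\Gamma$ and is congruent to $p_j$ modulo $\Lambda$. Hence it is the
	required lift of $\alpha$.
\end{proof}

\section{The Charney--Davis inequality in arbitrary dimension}
\label{sec:proofs}

\subsection{Flag spheres}

We first prove the analogue of the Singer conjecture for the twisted
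$\sigma$-vector.

\begin{theorem}
	\label{thm:singer}
	Let $L$ be a flag $\F$-homology sphere of dimension $d-1$, $d\geq 1$. Then
	$s_j(L)=0$ for all $j\neq d/2$.
\end{theorem}

\begin{proof}
	By Lemma~\ref{lem:dual}(ii) and Theorem~\ref{thm:acyclic}, we have
	$$ H^i(X,N)\cong H_{d-i}(X,N)=0\qquad\text{for } i\leq d-1. $$
	Apply Theorem~\ref{thm:square} to the barycentric subdivision of $X$, with
	$m=\lfloor (d-1)/2\rfloor$. This gives $H^j(X,E)=0$ for all $j<d/2$. For these
	$j$, we obtain $H_j(X,E)=0$ from \eqref{eq:uct}, and $H_{d-j}(X,E)=0$ from
	Lemma~\ref{lem:dual}(ii).
\end{proof}

For $d=2k$, Equation~\eqref{eq:euler} becomes $(-1)^k\kappa(L)=s_k(L)\geq 0$. This
proves Theorem~\ref{thm:cd}.

\subsection{Cubical manifolds}

Let $M$ be as in Corollary~\ref{cor:hopf}. Its vertex links are flag by Gromov's
criterion, and they are homology spheres of dimension $2k-1$ because $M$ is a
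manifold. A $j$-dimensional cube has $2^j$ corners, and the corners at a vertex $x$
correspond to the faces of $\lk_M(x)$ with $j$ vertices. Hence
$$ \chi(M)=\sum_x\kappa(\lk_M(x)), $$
and Corollary~\ref{cor:hopf} follows from Theorem~\ref{thm:cd}.

\subsection{Flag manifolds}

Let $L$ be as in Theorem~\ref{thm:mfld}, and set $d=2k$. Since $X^0$ is finite,
$H_j(X,X^0)$ and $H_j(X)$ agree for $j\geq 2$, with any coefficients. By
Lemma~\ref{lem:dual}(i) and Theorem~\ref{thm:acyclic}, we thus have $H^i(Y,N)=0$
for $i\leq 2k-2$. Theorem~\ref{thm:square} yields
$$ H^i(Y,E)=0\qquad\text{for } i\leq k-1 . $$

This has two consequences. Firstly, by Lemma~\ref{lem:dual}(i), we have $s_j(L)=0$
for all $j\geq k+1$. Secondly, by \eqref{eq:uct}, we have $H_i(Y,E)=0$ for
$i\leq k-1$. So the map
$$ H_j(X,E)\to H_j(X,Y;E) $$
is bijective for $j\leq k-1$ and surjective for $j=k$. By
Lemma~\ref{lem:dual}(iii), its target has dimension $2^n\tilde\beta_{j-1}(L,\F)$
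over $D$. Hence
$$ s_j(L)=\tilde\beta_{j-1}(L,\F)\ \text{ for } j\leq k-1,
\qquad s_k(L)\geq\tilde\beta_{k-1}(L,\F). $$
Substituting into \eqref{eq:euler} gives the first inequality of
Theorem~\ref{thm:mfld}.

If $L$ is a closed $3$-manifold, then $f_2=2f_3$ and $f_3=f_1-f_0$, so that
$16\kappa(L)=f_1-5f_0+16$. For connected $L$ this gives the second inequality, and
the proof of Theorem~\ref{thm:mfld} is complete.

\begin{remark}
	Characteristic two is essential in Section~\ref{sec:square}. For odd primes $p$,
	Avramidi, Okun and Schreve \cite{AOS1} construct closed, non-positively curved
	manifolds whose mod $p$ homology grows linearly in finite covers outside the
	middle dimension. Accordingly, our proof says nothing about complexes which are
	homology spheres only over $\mathbb{Q}$ or over a field of odd characteristic.
	It also leaves the conjecture of \cite{Bibby} open in odd characteristic.
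\end{remark}

\begin{remark}
	Gal \cite{Gal} conjectured that all entries of the $\gamma$-vector of a flag
	homology sphere are non-negative. In dimension $2k-1$, the last entry is
	$\gamma_k=(-4)^k\kappa(L)$, so Theorem~\ref{thm:cd} settles this entry. We do not
	obtain the other entries. In particular, we do not prove $\gamma_2\geq 0$ in
	dimensions five and higher.
\end{remark}

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AOS1}
G.~Avramidi, B.~Okun, and K.~Schreve.
Mod $p$ and torsion homology growth in nonpositive curvature.
{\em Invent. Math.}, 226:711--723, 2021.

\bibitem{AOS2}
G.~Avramidi, B.~Okun, and K.~Schreve.
Homology growth, hyperbolization, and fibering.
{\em Geom. Topol.}, 28:303--376, 2024.

\bibitem{Tight}
B.~Bagchi, B.~A. Burton, B.~Datta, N.~Singh, and J.~Spreer.
Efficient algorithms to decide tightness.
In {\em 32nd International Symposium on Computational Geometry}, volume~51 of
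{\em LIPIcs}, 2016. arXiv:1412.1547.

\bibitem{BD}
B.~Bagchi and B.~Datta.
On stellated spheres and a tightness criterion for combinatorial manifolds.
{\em European J. Combin.}, 36:294--313, 2014.

\bibitem{BBCG}
A.~Bahri, M.~Bendersky, F.~R. Cohen, and S.~Gitler.
The polyhedral product functor: a method of decomposition for moment-angle
complexes, arrangements and related spaces.
{\em Adv. Math.}, 225:1634--1668, 2010.

\bibitem{BergmanDicks}
G.~M. Bergman and W.~Dicks.
Universal derivations and universal ring constructions.
{\em Pacific J. Math.}, 79:293--337, 1978.

\bibitem{Bibby}
C.~Bibby, A.~Odesky, M.~Wang, S.~Wang, Z.~Zhang, and H.~Zheng.
Minimal flag triangulations of lower-dimensional manifolds.
{\em Involve}, 13:683--703, 2020.

\bibitem{CD}
R.~Charney and M.~Davis.
The Euler characteristic of a nonpositively curved, piecewise Euclidean manifold.
{\em Pacific J. Math.}, 171:117--137, 1995.

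\bibitem{Cohn}
P.~M. Cohn.
{\em Skew Fields: Theory of General Division Rings}.
Cambridge University Press, 1995.

\bibitem{DJ}
M.~W. Davis and T.~Januszkiewicz.
Right-angled Artin groups are commensurable with right-angled Coxeter groups.
{\em J. Pure Appl. Algebra}, 153:229--235, 2000.

\bibitem{DO}
M.~W. Davis and B.~Okun.
Vanishing theorems and conjectures for the $\ell^2$-homology of right-angled
Coxeter groups.
{\em Geom. Topol.}, 5:7--74, 2001.

\bibitem{DK}
G.~Duchamp and D.~Krob.
The lower central series of the free partially commutative group.
{\em Semigroup Forum}, 45:385--394, 1992.

\bibitem{FS}
S.~P. Fisher and P.~S\'anchez-Peralta.
Division rings for group algebras of virtually compact special groups and
$3$-manifold groups.
arXiv:2303.08165.

\bibitem{Gal}
\'S.~R. Gal.
Real root conjecture fails for five- and higher-dimensional spheres.
{\em Discrete Comput. Geom.}, 34:269--284, 2005.

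\bibitem{Gromov}
M.~Gromov.
Hyperbolic groups.
In {\em Essays in Group Theory}, pages 75--263. Springer, 1987.

\bibitem{JZ}
A.~Jaikin-Zapirain.
The universality of Hughes-free division rings.
{\em Selecta Math. (N.S.)}, 27:Paper No.~74, 2021.

\bibitem{Karu}
K.~Karu.
The $cd$-index of fans and posets.
{\em Compos. Math.}, 142:701--718, 2006.

\bibitem{LR}
N.~C. Leung and V.~Reiner.
The signature of a toric variety.
{\em Duke Math. J.}, 111:253--286, 2002.

\bibitem{OpenAI}
OpenAI.
The Singer conjecture in dimension four.
Preprint, github.com/openai/math, 2026.

\bibitem{PP}
S.~A. Papadakis and V.~Petrotou.
The characteristic 2 anisotropicity of simplicial spheres.
arXiv:2012.09815.

\bibitem{Stanley}
R.~P. Stanley.
Flag $f$-vectors and the $cd$-index.
{\em Math. Z.}, 216:483--499, 1994.

\bibitem{Steenrod}
N.~E. Steenrod.
Products of cocycles and extensions of mappings.
{\em Ann. of Math. (2)}, 48:290--320, 1947.

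\end{thebibliography}
}

\end{document}
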